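\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\px}{\partial_x}

\begin{document}

\title[The generalized Benjamin--Ono equation below the energy space]
{Global well-posedness and scattering for the defocusing generalized Benjamin--Ono equation below the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $u_t+\cH u_{xx}+(u^p)_x=0$ on the line, with $p\ge5$ odd, for large data of infinite energy. We prove global well-posedness in $H^s(\R)$ for $\frac12>s>\frac12-\frac1{p-1}$, the whole range between the energy space and the scaling exponent. For $p\geq7$ the solutions scatter and obey polynomial space-time bounds. The proof combines an almost conserved energy with a local in time interaction Morawetz estimate.
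\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for the defocusing generalized Benjamin--Ono equation
\begin{align}
&u_t+\cH u_{xx}+(u^p)_x=0,\qquad (t,x)\in\R\times\R,\label{ivp}\\
&u(0,x)=u_0(x)\in H^s(\R).\label{data}
\end{align}
Here $u$ is real valued, $p\ge5$ is an odd integer, and $\cH$ is the Hilbert transform, so that $\La:=\cH\px$ has symbol $|\xi|$.

By local well-posedness we mean that each datum has a neighborhood in $H^s$ on which solutions exist for a common time $T>0$, are unique in a suitable subspace of $C([-T,T];H^s)$, and depend continuously on the data. The problem is globally well-posed if $T$ can be taken arbitrarily large. A global solution scatters in $H^s$ if $W(-t)u(t)$ converges in $H^s$ as $t\to\pm\infty$, where $W(t)=e^{-t\px\La}$.

Smooth solutions conserve the mass $\|u\|_{L^2}^2$ and the energy
\[
E(u)=\int e(u)\,dx,\qquad e(u)=\tfrac12(\La^{1/2}u)^2+\tfrac1{p+1}u^{p+1}.
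\]
The equation is invariant under the scaling
\begin{equation}\label{scaling}
u^{[\lambda]}(t,x)=\lambda^{-\frac1{p-1}}u(t/\lambda^2,x/\lambda),
\end{equation}
which preserves the norm of $\dot H^{s_c}$ for $s_c=\frac12-\frac1{p-1}$.

Let us recall what is known. Small data were treated by Kenig, Ponce and Vega \cite{KPV} and by Molinet and Ribaud \cite{MR1}. Large data are harder even locally in time. Local smoothing recovers the derivative in the nonlinearity only at the price of a maximal function norm, and that norm is not small on short intervals. This was overcome with a gauge transform by Molinet and Ribaud \cite{MR2}, for $p=5$ and $s>\frac14$ by Burq and Planchon \cite{BP}, and for all $p\ge5$ and $s\ge s_c$ by Vento \cite{V}.

In the energy space $H^{1/2}$ the conservation laws make the solutions global. Large data scattering in $H^{1/2}$ is due to Kim and Kwon \cite{KK}, who used compactness and a version of Tao's monotonicity formula \cite{T}. For energy space scattering with stronger dispersion see \cite{FLPV,CLS}. To our knowledge, global existence for large data in \eqref{ivp}--\eqref{data} was not known for any $s<\frac12$. We obtain it in the entire subcritical range.

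\begin{thm}\label{main}
Let $p\ge5$ be odd and $s_c<s<\frac12$. Then \eqref{ivp}--\eqref{data} is globally well-posed in $H^s(\R)$, and for some $C=C(p,s)$
\begin{equation}\label{growth}
\|u(t)\|_{H^s}\le C(1+\|u_0\|_{H^s})^C\exp\big(C\sqrt{\log(2+|t|)}\big).
\end{equation}
If $p\ge7$, then $u$ scatters in $H^s$ and
\begin{equation}\label{uniform}
\|u\|_{L^\infty_tH^s_x(\R\times\R)}+\|u\|_{L^{3(p-1)}_{t,x}(\R\times\R)}\le C(1+\|u_0\|_{H^s})^C.
\end{equation}
\end{thm}

The proof requires less than any positive number of derivatives above scaling.

\begin{thm}\label{main2}
For each odd $p\ge5$ there is $\beta>0$ with the following property. If
\[
\int\langle\xi\rangle^{2s_c}e^{2\beta\sqrt{\log\langle\xi\rangle}}\,|\hat u_0(\xi)|^2\,d\xi<\infty,
\]
then the $H^{s_c}$ solution with datum $u_0$ is global. For $p\ge7$ it scatters in $H^{s_c}$.
\end{thm}

We do not reach general data in $H^{s_c}$, and we do not prove scattering for $p=5$.

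Our scheme comes from the work of De Silva, Pavlovi\'c, Staffilani and Tzirakis \cite{DPST} on the $L^2$-critical Schr\"odinger equation, which builds on Fang and Grillakis \cite{FG}. It has two ingredients, an almost conserved energy in the sense of the $I$-method \cite{CKSTT1,CKSTT2} and a local in time Morawetz estimate. Each supplies the hypothesis of the other.

For the first ingredient we cannot add up increments over short intervals, since that would stop far from $s_c$. We instead pair the energy density of the low frequencies with a quadratic density of the high frequencies, and obtain a linear recursion in frequency for the resulting bilinear norms. This device is due to Su and Zhao \cite{SZ}, who used it for the cubic Schr\"odinger equation on $\R^3$. See also Wang \cite{W} for $\R^2$ and Dodson \cite{D} for radial data.

In those papers the low frequencies act perturbatively on the high ones. That is false here. A fast wave crossing a slow background $v$ acquires a phase of size $\int v^{p-1}dx$, which does not decay with the frequency of the wave and is not controlled by the energy. We therefore never compare the high frequencies with a free wave. We use only density-flux identities and bilinear $L^2$ bounds, in the manner of Ifrim and Tataru \cite{IT}. The error terms have odd symbols, and we show that this alone provides the cancellation we need (Lemma \ref{division}).

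The second ingredient is the estimate
\begin{equation}\label{intromor}
\int_I\|v(t)\|_{L^\infty_x}^{2p+4}\,dt\lesssim(1+\|u\|_{L^2})^4\,|I|^{1/3},\qquad |I|\ge1,
\end{equation}
for the low frequency part $v$ of the rescaled solution. We obtain it by localizing the monotonicity formula of \cite{T,KK} to a spatial scale $R$. The exponent must be below $\frac12$, because free waves decay only like $t^{-1/2}$. Commutators with $\La$ have size $R^{-1}$, which would give exactly $\frac12$. We absorb them in the defect of a Cauchy--Schwarz inequality and are left with an error $R^{-2}$ (Lemma \ref{mono}).

The ingredients are combined as follows. We rescale until the modified energy is at most $\delta^2\ll1$; the mass is then bounded by a power of $1/\delta$. The modified energy is almost conserved on $J$ as long as either $|J|$ or $\int_J\int u^{p+1}$ stays below $\exp(c\log^2(1/\delta))$. The first alternative gives global existence. For $p\ge7$, \eqref{intromor} bounds $\int_J\int u^{p+1}$ by a power of the mass, so the second alternative holds for all time.

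Section 2 contains notation, known results and the localized monotonicity formula. The bilinear estimates are proved in Section 3. In Section 4 we derive the almost conservation law and \eqref{intromor}. Section 5 completes the proofs of the theorems.

\section{Preliminaries}

We write $A\lesssim B$ for $A\le CB$, where $C$ may depend on $p$ and on the exponent $\gamma$ in \eqref{weight}. We put $\langle x\rangle=(1+x^2)^{1/2}$ and normalize the Fourier transform by $f(x)=\int e^{ix\xi}\hat f(\xi)d\xi$. The spectrum of a function is the support of its spatial Fourier transform, and $T_\psi$ is the multiplier with symbol $\psi$.

A \emph{translate} is always a spatial translate by an amount independent of time. An \emph{average} of a family of functions is its integral against a measure of total variation $O(1)$ that does not depend on $(t,x)$. We write $f\preceq g$ if $|f|$ is bounded by an average of translates of $g$.

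\subsection{Strichartz estimates and local theory}
On positive and on negative frequencies $W(t)$ is a Schr\"odinger group. Hence, if $f_t+\px\La f=g$ on an interval $I\ni t_0$, then
\begin{equation}\label{str}
\|f\|_{L^\infty_tL^2_x(I\times\R)}+\|f\|_{L^6_{t,x}(I\times\R)}\lesssim\|f(t_0)\|_{L^2}+\|g\|_{L^{6/5}_{t,x}(I\times\R)}.
\end{equation}
We use the following known facts.

\begin{prop}\label{lwp}
Let $p\ge5$ be odd.

{\rm(i)} The problem \eqref{ivp}--\eqref{data} is locally well-posed in $H^s$ for every $s\ge s_c$.

{\rm(ii)} If $u_0\in H^\infty$, the solution is global and belongs to $C^\infty(\R;H^\infty)$.
\end{prop}

Part (i) is Vento's theorem \cite{V}, and uniqueness is always understood in his class. Part (ii) is global well-posedness in the energy space together with persistence of regularity; see \cite{MR2,BP,KK}. Until the last step of Section 5, all solutions are as in (ii).

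\subsection{Littlewood--Paley theory and the modified energy}
Let $0\le\varphi\le1$ be smooth, even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The letters $K,L,M$ denote elements of $2^{\mathbb Z}$. Let $f_{\le L}=P_{\le L}f=T_{\varphi(\cdot/L)}f$ and $f_L=f_{\le L}-f_{\le L/2}$. Van der Corput's lemma on each half line gives
\begin{equation}\label{disp}
\|W(t)\px P_{\le1}f\|_{L^\infty}\lesssim|t|^{-1/2}\|f\|_{L^1}.
\end{equation}

Fix $0<\gamma<\frac1{p-1}$. Let $0<\delta\le1$, and let $\omega(L)$, $L\ge1$, satisfy
\begin{equation}\label{weight}
\omega(1)=1,\qquad\omega(L)\le\omega(2L)\le2^\gamma\omega(L),\qquad\sum_{L\geq1}\omega(L)^{-1}\le\delta^{-1/2}.
\end{equation}
The modified energy is
\[
\cE(f)=E(f_{\le1})+\sum_{L>1}L^{2s_c}\omega(L)^2\|f_L\|_{L^2}^2.
\]
For $\omega(L)=L^{s-s_c}$ it plays the role of $E(If)$, with the threshold of the $I$-operator scaled to $1$; a similar form is used in \cite{W}. Set
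\begin{equation}\label{env}
c_L=\begin{cases}\delta L^{-1/2},&L\le1,\\ \delta L^{-s_c}\omega(L)^{-1},&L\ge1,\end{cases}
\qquad\ep_L=L^{s_c}c_L.
\end{equation}

\begin{lem}\label{envlem}
If $\cE(f)\le2\delta^2$, then $E(f_{\le L})\lesssim Lc_L^2$ for all $L$.
\end{lem}

\begin{proof}
For $L<1$ use $f_{\le L}=P_{\le L}f_{\le1}$. For $M>1$ we have $\|\La^{1/2}f_M\|_{L^2}^2\lesssim Mc_M^2$, and Bernstein's inequality gives $\|f_M\|_{L^{p+1}}^{p+1}\lesssim Mc_M^2\ep_M^{p-1}\le Mc_M^2$. Since $Mc_M^2$ grows geometrically for $M\ge1$, the triangle inequality gives the claim for $L\ge1$.
\end{proof}

\subsection{A localized monotonicity formula}\label{secmono}
Let $\chi_0$ be the convolution of $\langle x\rangle^{-2}$ with a nonzero, nonnegative, even Schwartz function with spectrum in $[-1,1]$. Since $\La\langle x\rangle^{-2}=(1-x^2)\langle x\rangle^{-4}$, we have
\[
\chi_0\sim\langle x\rangle^{-2},\qquad|\chi_0'|+|\chi_0''|+|\La\chi_0|\lesssim\chi_0.
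\]
For $R\ge1$ and $z\in\R$ let $\chi(x)=\chi_0((x-z)/R)$, and let $\Phi$ be a primitive of $\chi$. Denote the inner product and norm of $L^2(\chi\,dx)$ by $(\cdot,\cdot)_\chi$ and $\|\cdot\|_\chi$. The multiplier $P$ with symbol $\varphi(R\xi)$ is bounded on this space, because $\chi(x+y)\lesssim\langle y/R\rangle^2\chi(x)$. Put
\[
\cK=\px[\La,\Phi]-\chi\La.
\]
Kernel estimates like the following go back to Kenig and Martel \cite{KM}.

\begin{lem}\label{comm}
For real $f\in H^\infty$,
\begin{gather}
\|\chi^{-1/2}\cK f\|_{L^2}\lesssim R^{-1}\|f\|_{L^2},\label{K1}\\
\Big|\int\La f\,\cK f\Big|\lesssim R^{-2}\|f\|_{L^2}^2,\qquad
\Big|\int f\,\cK f\Big|\lesssim R^{-1}\|f\|_{L^2}\|Pf\|_\chi.\label{K2}
\end{gather}
\end{lem}

\begin{proof}
For \eqref{K1} we may take $R=1$ and $z=0$. From $\La f(x)=\frac1\pi\,\mathrm{p.v.}\int\frac{f(x)-f(y)}{(x-y)^2}dy$ one finds
\[
\cK f(x)=\frac2\pi\,\mathrm{p.v.}\int\frac{\chi(x)(x-y)-\Phi(x)+\Phi(y)}{(x-y)^3}f(y)\,dy.
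\]
For $|x-y|\le1$ the kernel is $\frac{\chi'(x)}{\pi(x-y)}+O(\chi(x))$. For $|x-y|\ge1$ it is $O(\langle x\rangle^{-1}|x-y|^{-2})$, since $|\Phi(x)-\Phi(y)|\lesssim|x-y|/\langle x\rangle$. So \eqref{K1} follows from Young's inequality and the $L^2$ bound for the truncated Hilbert transform.

Next, the Leibniz rule gives
\[
\cK=\chi'\cH+\cK_0,\qquad\cK_0=[\cH,\chi']+2[\cH,\chi]\px+[\cH,\Phi]\px^2.
\]
If $g$ is bounded with spectrum in $[-1/R,1/R]$, then $[\cH,g]=P[\cH,g]P$, because the commutator only links frequencies of opposite sign. Thus $\cK_0=P\cK_0P$, and $\|\cK_0\|_{L^2\to L^2}\lesssim R^{-1}$ by \eqref{K1}. The first bound in \eqref{K2} follows from
\[
\int\La f\,\cK f=-\frac12\int\chi''(\cH f)^2+\int\La Pf\,\cK_0f.
\]
Finally $\int\chi'f\cH f=-\frac12\int f[\cH,\chi']f$, so $\int f\cK f=\int Pf\,\cK Pf$. Now \eqref{K1} gives the second bound.
\end{proof}

Suppose that $v$ is real and smooth with values in $H^\infty$, and that
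\begin{equation}\label{veq}
v_t+(\mu+G)_x=0,\qquad\mu=\La v+v^p.
\end{equation}
Let $\tilde e=\frac12v\La v+\frac1{p+1}v^{p+1}$, and define
\begin{gather*}
m=(v,v)_\chi,\qquad a=(v,\La v)_\chi,\qquad b=(v,v^p)_\chi,\\
\mathfrak e=\int\chi\tilde e=\frac a2+\frac b{p+1},\qquad\tau=\int v\,\cK v,\\
\mathfrak j=2a+\frac{2p}{p+1}b+\tau,\qquad
\mathfrak k=\frac12(\mu,\mu+\La v)_\chi+\frac12\int\mu\,\cK v.
\end{gather*}
We have $-2\int\Phi v\,\px\La v=2a+\tau$ and $\int\Phi\tilde e_t=\int v_t(\Phi\mu+\frac12[\La,\Phi]v)$. Integration by parts therefore yields
\begin{align}
\int\Phi\,(v^2)_t&=\mathfrak j-2\int\Phi vG_x,\label{massflux}\\
\int\Phi\,\tilde e_t&=\mathfrak k-\int\Phi\Big(\mu G_x+\frac12(G\La v)_x\Big)+\frac12\int G\,\cK v.\label{enflux}
\end{align}

\begin{lem}\label{mono}
If $p\ge7$ and $\|v\|_{L^2}^2\le\cM$, then $m\mathfrak k-\mathfrak e\mathfrak j\ge\frac1{10}b^2-CR^{-2}\cM m$.
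\end{lem}

\begin{proof}
Assume $v\ne0$, and put $X=\La v$ and $Y=v^p$. By Lemma \ref{comm},
\[
\mathfrak k\ge\|X\|_\chi^2+\tfrac32(X,Y)_\chi+\tfrac9{20}\|Y\|_\chi^2-CR^{-2}\cM.
\]
Convexity and the integral formula for $\La$ give the pointwise inequality $v^p\La v\ge\frac1{p+1}\La(v^{p+1})$, as in \cite{CC}. Hence $(X,Y)_\chi\ge-CR^{-1}b$, and
\[
\mathfrak k\ge\int\chi\,q(X,Y)-C(R^{-1}b+R^{-2}\cM),\qquad q(X,Y)=X^2+\tfrac{p+2}{p+1}XY+\tfrac9{20}Y^2.
\]
Since $\frac{p+2}{p+1}\le\frac98$, we have $q(X,Y)\ge\frac14X^2$. Decompose $X=\frac amv+X^\perp$ and $Y=\frac bmv+Y^\perp$ orthogonally in $L^2(\chi\,dx)$. Then
\[
m\int\chi\,q(X,Y)\ge q(a,b)+\frac m4\|X^\perp\|_\chi^2.
\]
On the other hand,
\[
\mathfrak e(\mathfrak j-\tau)=a^2+\tfrac{p+2}{p+1}ab+\tfrac{2p}{(p+1)^2}b^2\le q(a,b)-\tfrac15b^2.
\]
It follows that
\begin{equation}\label{mono1}
m\mathfrak k-\mathfrak e\mathfrak j\ge\frac{b^2}5+\frac m4\|X^\perp\|_\chi^2-|\mathfrak e\tau|-Cm(R^{-1}b+R^{-2}\cM).
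\end{equation}
From $\frac amPv=PX-PX^\perp$ we get $|a|\,\|Pv\|_\chi\lesssim m(R^{-1}\cM^{1/2}+\|X^\perp\|_\chi)$. Also $\|Pv\|_\chi\lesssim m^{1/2}$. By \eqref{K2},
\[
|\mathfrak e\tau|\lesssim R^{-1}\cM^{1/2}\big(m\|X^\perp\|_\chi+bm^{1/2}\big)+R^{-2}\cM m.
\]
Insert this in \eqref{mono1}, and use Young's inequality and $m\lesssim\cM$.
\end{proof}

\section{The main estimates}

Let $J$ be a compact interval. In this section all space-time norms and integrals $\iint$ are over $J\times\R$. Let $(c_L)$ be any positive sequence such that $L^{1/2}c_L$ is nondecreasing and $\ep_L=L^{s_c}c_L$ is nonincreasing, for instance \eqref{env}. We assume that
\begin{equation}\label{hyp}
\sup_{t\in J}E(u_{\le L}(t))\lesssim Lc_L^2\qquad\text{for all }L.
\end{equation}
In particular $\|u_L\|_{L^\infty_tL^2_x}\lesssim c_L$.

Write $u_L=w_L+\bar w_L$, where $w_L$ has positive frequencies. For a small dyadic constant $\kappa$ define
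\begin{align*}
A_L&=\sup_y\iint e(u_{\le\kappa L})(t,x)\,|w_L(t,x+y)|^2,\\
B_L&=L^{-1}\max_{\kappa L\le M\le L}\ \sup_y\iint\big|\px\big(w_L(t,x)\bar w_M(t,x+y)\big)\big|^2,\\
Z_L&=c_L^{-4}(A_L+B_L),\qquad Z_L^*=\sup_{M\ge L}Z_M,\qquad\cS(J)=\iint u^{p+1}.
\end{align*}
These quantities are finite because $u\in C(J;H^\infty)$.

\begin{prop}\label{mainprop}
There are constants $\kappa$, $C_*$ (both dyadic) and $\ep_*\in(0,1)$ such that the following holds whenever $\ep_L\le\ep_*$. First,
\begin{equation}\label{rec}
Z_L\lesssim1+\ep_L^{2/3}Z^*_{L/C_*}.
\end{equation}
Second, for $t,t'\in J$,
\begin{equation}\label{incr}
\begin{split}
\big|\|u_L(t)\|_{L^2}^2-\|u_L(t')\|_{L^2}^2\big|&\lesssim c_L^2\ep_L^2Z^*_{L/C_*},\\
\big|E(u_{\le L}(t))-E(u_{\le L}(t'))\big|&\lesssim Lc_L^2\ep_L^2Z^*_{L/C_*}.
\end{split}
\end{equation}
Third, if also $L\le1$, then
\begin{equation}\label{crude}
Z_L\lesssim\ep_L^{-4}\big(1+\min\{|J|,\cS(J)\}\big).
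\end{equation}
\end{prop}

The solution $u^{[L]}$ satisfies \eqref{hyp} on $L^2J$ with the sequence $c_M'=L^{s_c}c_{LM}$, and its $Z_M$ equals $Z_{LM}$. For $L\le1$ this rescaling does not increase $|J|$ or $\cS(J)$. It thus suffices to treat $L=1$. For the rest of the section we write
\[
\ep=c_1\le1,\qquad Z=Z^*_{1/C_*}.
\]
Constants in the next four lemmas may depend on $\kappa$. The choice of $\kappa$, made after \eqref{absorb}, does not involve them.

\subsection{Products}
A \emph{block} is a translate of $T_\psi u$, where $\psi$ has compact support and $T_\psi$ has an integrable kernel. It is \emph{oscillating} if $0\notin\operatorname{supp}\psi$. Only finitely many symbols $\psi$, determined by $p$ and $\kappa$, will occur, and $C_*$ is taken large in terms of them. If $\psi\in C_c^\infty$, then $|\xi|\psi$, $|\xi|^{1/2}\psi$ and $\operatorname{sgn}(\xi)|\xi|^{1/2}\psi$ all have integrable kernels. We use the null form
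\[
Q(f,g)=g\La f-f\La g,
\]
whose symbol is $|\xi_1|-|\xi_2|$.

\begin{lem}\label{blocks}
Let $f,f_j$ be blocks and $h,h_j$ oscillating blocks. Uniformly in all translations,
\begin{gather}
\|f\|_{L^\infty}\lesssim\ep^{\frac2{p+1}},\qquad\|h\|_{L^8}^8\lesssim Z\ep^8,\qquad\|Q(h_1,h_2)\|_{L^2}^2\lesssim Z\ep^4,\label{b1}\\
\iint|h_1h_2f_1\cdots f_{p+1}|+\|hf_1\cdots f_{p-2}\|_{L^2}^2\lesssim Z\ep^4,\label{b2}\\
\iint|h_1h_2h_3f_1\cdots f_p|\lesssim Z\ep^{14/3}.\label{b3}
\end{gather}
If the symbol of $h$ is supported in $|\xi|\ge r$, and that of $f$ is smooth and supported in $|\xi|\le\kappa r/2$, then
\begin{equation}\label{b4}
\|h\La^{1/2}f\|_{L^2}^2+\|h\La f\|_{L^2}^2+\|hf_x\|_{L^2}^2\lesssim Z\ep^4.
\end{equation}
\end{lem}

\begin{proof}
The $L^\infty$ bound follows from Bernstein's inequality and the potential energy in \eqref{hyp}. An oscillating block is an average of translates of finitely many $w_M$ and $\bar w_M$ with $M\sim1$. We may therefore replace each $h$ or $h_j$ by one of these, and we note that $c_M\sim\ep$.

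For $\rho=|w_M|^2$, the inequality $\|\rho\|_{L^4_x}^4\lesssim\|\rho\|_{L^1_x}^2\|\rho_x\|_{L^2_x}^2$ and the definition of $B_M$ give the $L^8$ bound.

In \eqref{b4} we have $M\ge r/2$. So $\La^{1/2}f$, $\La f$ and $f_x$ are averages of translates of $\La^{1/2}u_{\le\kappa M}$, and the definition of $A_M$ applies.

For the null form, let $w,w'$ be translates of $w_M,w_{M'}$ with $M'\le M$. If $M'<\kappa M$, we use $A_M$ in the same way. Otherwise we use $B_M$ and $B_{M'}$, together with
\[
|Q(w,\bar w')|=|\px(w\bar w')|,\qquad|Q(w,w')|^2=|\px(w\bar w')|^2-\px|w|^2\,\px|w'|^2.
\]

Next, $f$ is the sum of an average of translates of $u_{\le\kappa M}$ and an oscillating block. Apply Jensen's inequality and $A_M$ to the first part. Apply the $L^8$ and $L^\infty$ bounds to the second, noting that $p+3\ge8$. This gives $\iint|w_M|^2|f|^{p+1}\lesssim Z\ep^4$. Since $2(p-2)\ge p+1$, \eqref{b2} follows from the arithmetic-geometric mean inequality. For \eqref{b3} use in addition H\"older's inequality and
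\[
|h|^3|f|^p=\big(|h|^2|f|^{p+1}\big)^{5/6}\big(|h|^8\big)^{1/6}|f|^{(p-5)/6}.\qedhere
\]
\end{proof}

We now dispose of the very high frequencies in the nonlinearity. Let $K_0=16/\kappa$ and
\[
U=u_{\le K_0},\qquad F=P_{\le2}(u^p-U^p).
\]

\begin{lem}\label{tail}
We have $\|F\|_{L^2}\lesssim Z^{1/2}\ep^3$. If $g\preceq e(u_{\le4})^{1/2}$ and $\tilde F\preceq|F|$, then $\iint|g\tilde F|\lesssim Z\ep^4$.
\end{lem}

\begin{proof}
Write
\[
u^p-U^p=\sum_{M>K_0}\ \sum_{j=0}^{p-1}u_M\,u_{\le M}^j\,u_{\le M/2}^{p-1-j}.
\]
Fix a dyadic $\theta\le1/(8p)$, and split each of the last $p-1$ factors into $u_{\le\theta M}$ and a remainder. The term $u_Mu_{\le\theta M}^{p-1}$ has spectrum in $|\xi|\ge M/4$, so $P_{\le2}$ annihilates it.

Each remaining term has the form $u_MV_M$. After rescaling by $M$, the function $V_M$ is a product of $p-1$ blocks, one of them oscillating. Applying \eqref{b2} to $u^{[M]}$, we get
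\[
\|V_M\|_{L^2}\lesssim M^{-1/2}Z^{1/2}\ep_M^2\le M^{-1/2}Z^{1/2}\ep^2.
\]
By Bernstein's inequality, $\|P_{\le2}(u_MV_M)\|_{L^2}\lesssim c_M\|V_M\|_{L^2}$. By Jensen's inequality, $e(u_{\le4})\preceq e(u_{\le\kappa M})$. Hence $\|gu_M\|_{L^2}\lesssim Z^{1/2}c_M^2$, uniformly in translations of $g$. Since $c_M\le\ep$, both claims follow on summing over $M$.
\end{proof}

\subsection{Odd symbols}
For $n\ge p+1$ and $\xi\in\R^n$ let $\eta=\xi_1+\dots+\xi_n$, and put
\[
S_\sigma(t,x)=\int_{\R^n}e^{ix\eta}\sigma(\xi)\prod_{j=1}^n\hat u(t,\xi_j)\,d\xi.
\]
We call $\sigma$ \emph{admissible} if
\[
\sigma=\sigma_0+\sum_{j=1}^n|\xi_j|\sigma_j,\qquad\sigma_0,\dots,\sigma_n\in C_c^\infty(\R^n\setminus\{0\}),
\]
and $\sigma(-\xi)=-\sigma(\xi)$ whenever $\eta=0$. We call it \emph{paired} if, in addition, the supports of the $\sigma_j$ avoid the coordinate axes.

\begin{lem}\label{division}
Fix an admissible $\sigma$. If $\Phi(t,x)$ and $\Phi_x$ are bounded, then
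\[
\Big|\iint\Phi S_\sigma\Big|\lesssim\|\Phi\|_{L^\infty}Z\ep^4+\sup\iint|\Phi_x|\,|f_1\cdots f_n|.
\]
The supremum is over blocks with symbols in a finite set depending on $\sigma$, and $f_1$ is oscillating. One may take $f_2$ oscillating as well if $\sigma$ is paired, or if $\Phi$ has spectrum in $[-r_0,r_0]$ for a certain $r_0=r_0(\sigma)>0$.
\end{lem}

\begin{proof}
We may assume that $\sigma$ is symmetric. By compactness and a partition of unity, it suffices to treat $\zeta\sigma$, where $\zeta$ is a smooth cutoff to a sufficiently small cube centered at a point $\xi^0\ne0$.

By Fourier inversion, a smooth symbol supported in this cube produces an average of products $f_1\cdots f_n$. Here $f_j$ is a block with smooth symbol supported near $\xi_j^0$, and it is oscillating if $\xi^0_j\ne0$. A factor $|\xi_j|$ replaces $f_j$ by the block $\La f_j$. There are three cases.

\smallskip
\noindent\textbf{Case 1: $\eta(\xi^0)\ne0$.} We divide the symbol by $i\eta$ and integrate by parts in $x$. This gives the second term of the estimate. There are two oscillating factors unless $\xi^0$ lies on a coordinate axis. In that event the contribution vanishes if $\sigma$ is paired. It also vanishes if $\Phi$ has spectrum in $[-r_0,r_0]$ and $|\eta|>r_0$ on the cube.

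\smallskip
\noindent\textbf{Case 2: $\eta(\xi^0)=0$, and two nonzero coordinates have different moduli.} Call them $\xi^0_1$ and $\xi^0_2$. Their sum is not zero, so a third coordinate $\xi_3^0$ is nonzero. Dividing the symbol by $|\xi_1|-|\xi_2|$, we obtain an average of products $Q(f_1,f_2)f_3\cdots f_n$ with $f_1,f_2,f_3$ oscillating. Since $n-3\ge p-2$, these are $O(Z\ep^4)$ in $L^1$ by \eqref{b1} and \eqref{b2}.

\smallskip
\noindent\textbf{Case 3: $\eta(\xi^0)=0$, and all nonzero coordinates have the same modulus.} Call them $\xi^0_1,\dots,\xi^0_l$. Exactly half of them are positive. So for $\xi$ on the line through $0$ and $\xi^0$, the point $-\xi$ is a permutation of $\xi$. Being symmetric and odd, $\sigma$ vanishes on this line.

The function $\sigma-\sum_{j>l}|\xi_j|\sigma_j$ also vanishes on the line, and it is smooth near $\xi^0$. Near $\xi^0$ the line is the common zero set of $n-1$ independent linear forms, namely
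\[
\xi_j\quad(j>l)\qquad\text{and}\qquad
\begin{cases}\eta&\text{if }l=2,\\ |\xi_1|-|\xi_j|\quad(2\le j\le l)&\text{if }l\ge4.\end{cases}
\]
By Taylor's formula, $\zeta\sigma$ is a sum of smooth multiples of these forms and of $|\xi_j|$, $j>l$.

The multiple of $\eta$ is treated as in Case 1, and has two oscillating factors. The multiples of $|\xi_1|-|\xi_j|$ are treated as in Case 2, since $l\ge4$. For the multiples of $\xi_j$ or $|\xi_j|$ with $j>l$, we put $f_1\px f_j$ or $f_1\La f_j$ in $L^2$ by \eqref{b4}. The other $n-2$ factors include the oscillating block $f_2$, and their product is in $L^2$ by \eqref{b2}. The result is again $O(Z\ep^4)$ in $L^1$.
\end{proof}

\subsection{The source terms}
The function $w_M$ solves $\partial_tw_M=i\px^2w_M$ up to a nonlinear term. For $w=w_M$ with $\kappa\le M\le1$, let
\[
\rho=|w|^2,\qquad j=2\operatorname{Im}(\bar ww_x),\qquad\Pi=4|w_x|^2-\rho_{xx}.
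\]
We also need a density whose flux is pointwise nonnegative:
\[
\rho^\flat=\int_{\R^2}e^{ix(\xi-\xi')}\,\frac{\hat w_1(\xi)\overline{\hat w_1(\xi')}}{\xi+\xi'}\,d\xi\,d\xi'.
\]
It is an average of products of a translate of $w_1$ and a translate of $\bar w_1$. We have
\begin{equation}\label{laws}
\rho_t+j_x=S^\rho,\qquad j_t+\Pi_x=S^j,\qquad\rho^\flat_t+\px|w_1|^2=S^\flat.
\end{equation}
Each of the three densities equals $\mathcal B(u,u)$ for a symmetric bilinear multiplier $\mathcal B$ whose symbol $\mathfrak b$ is smooth and supported in $\{\kappa/2\le|\xi_1|,|\xi_2|\le2\}$. The corresponding source is $S=-2\mathcal B(u,(u^p)_x)$. Below, $S$ denotes any of these sources.

For $K\in\{\kappa,1\}$, the function $v=u_{\le K}$ solves \eqref{veq} with the commutator
\[
G=P_{\le K}(u^p)-v^p.
\]

\begin{lem}\label{sources}
{\rm(i)} We have $\|G\|_{L^2}\lesssim Z^{1/2}\ep^2$ and $|\iint S|+|\iint\mu G_x|\lesssim Z\ep^4$.

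{\rm(ii)} Let $\|\Phi\|_{L^\infty}\lesssim\ep^2$. If $\Phi_x$ is an average of products of two oscillating blocks, then
\[
\Big|\iint\Phi S\Big|+\Big|\iint\Phi\mu G_x\Big|\lesssim Z\ep^{14/3}.
\]
The bound for $\Phi S$ also holds if $\Phi_x$ is a translate of $e(u_{\le\kappa})$.

{\rm(iii)} There is $r_0>0$ such that, if $\Phi,\Psi$ have spectrum in $[-r_0,r_0]$, $\Phi_x\preceq v^2$ and $\Psi_x\preceq|v\La v|+v^{p+1}$, then
\[
\Big|\iint\Phi\Big(\mu G_x+\frac12(G\La v)_x\Big)\Big|+\Big|\iint\Psi vG_x\Big|\lesssim(1+\|\Phi\|_{L^\infty}+\|\Psi\|_{L^\infty})Z.
\]
\end{lem}

\begin{proof}
Split
\[
S=-2\mathcal B(u,(U^p)_x)-2\mathcal B(u,F_x),\qquad G=G_0+P_{\le K}F,
\]
where $G_0=P_{\le K}(U^p)-v^p$.

The terms containing $F$ are covered by Lemma \ref{tail}. Indeed, $\mathcal B(u,F_x)$ is an average of products of translates of $\La^{1/2}u_{\le4}$ and of $F$. Moreover each of $v_x$, $\La v$ and $v^p$ is $\preceq e(u_{\le4})^{1/2}$. In (iii) we first integrate by parts in the terms with $(G\La v)_x$ and $vG_x$, and use $|\Phi_x|\lesssim1$ and $\Psi_xv\preceq e(u_{\le4})^{1/2}$.

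The symbol of $G_0$ is smooth, even and compactly supported. It vanishes when all $|\xi_j|\le K/p$. So $G_0$ is an average of products of $p$ blocks, one of them oscillating, and $\|G_0\|_{L^2}\lesssim Z^{1/2}\ep^2$ by \eqref{b2}. Moreover
\[
v\,\px G_0,\qquad\La v\,\px G_0,\qquad v^p\px G_0,\qquad\px(G_0\La v)
\]
have odd symbols, which are admissible. The symbol of $\mathcal B(u,(U^p)_x)$ is
\[
i(\eta-\xi_1)\,\mathfrak b(\xi_1,\eta-\xi_1)\prod_{j\ge2}\varphi(\xi_j/K_0).
\]
It is odd on $\eta=0$ because $\mathfrak b(\xi,-\xi)$ is even. Hence it is admissible and paired.

We now apply Lemma \ref{division}. The choice $\Phi=1$ gives (i). In the first part of (ii), the term with $\Phi_x$ has three oscillating factors and at least $p$ others, so \eqref{b3} applies. In (iii) it has two oscillating factors and at least $p+1$ others, so \eqref{b2} applies.

For the last part of (ii), write $\La^{1/2}u_{\le\kappa}=\La^{1/2}u_{\le\theta}+h$ with $h$ oscillating. Here $\theta$ is a dyadic constant, so small that \eqref{b4} applies to $u_{\le\theta}$ and the oscillating factors $f_1,f_2$. The contribution of $h^2$ is bounded by \eqref{b3}. For $(\La^{1/2}u_{\le\theta})^2$ and $u_{\le\kappa}^{p+1}$ we use \eqref{b4} and \eqref{b2}, with $f_3,\dots,f_{p+1}$ in $L^\infty$. This gives $Z\ep^{4+2(p-1)/(p+1)}\le Z\ep^{14/3}$.
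\end{proof}

\subsection{Proof of Proposition \ref{mainprop}}
Recall that $L=1$. We have $\frac d{dt}\|u_1\|_{L^2}^2=2\int S^\rho$ and $\frac d{dt}E(v)=-\int\mu G_x$. So \eqref{incr} is Lemma \ref{sources}(i), applied on the interval between $t$ and $t'$.

\smallskip
\noindent\textbf{The bound for $B_1$.} Let $w=w_1$, and let $w'$ be a translate of $w_M$, $\kappa\le M\le1$. Denote the quantities attached to $w'$ by $\rho',j',\Pi'$. We use the interaction functional of \cite{PV,CGT},
\[
\int_{x>x'}\big(j(x)\rho'(x')+j'(x)\rho(x')\big)\,dx\,dx'=O(\ep^4).
\]
By \eqref{laws}, its time derivative is
\[
\int(\Pi\rho'+\Pi'\rho-2jj')\,dx=4\int|\px(w\bar w')|^2\,dx
\]
plus four source terms. After a translation each of these has the form $\int\Phi S$, where $\|\Phi\|_{L^\infty}\lesssim\ep^2$ and $\pm\Phi_x$ is a translate of one of the four densities. Lemma \ref{sources}(ii) gives $B_1\lesssim\ep^4+Z\ep^{14/3}$.

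\smallskip
\noindent\textbf{The bound for $A_1$.} Let $v=u_{\le\kappa}$ and $g=\La^{1/2}v$. Fix $y$ and put
\[
\Phi(t,x)=\int_{x+y}^\infty\rho^\flat\,dx',\qquad\Psi(t,x)=\int_{-\infty}^{x-y}e(v)\,dx'.
\]
Both are $O(\ep^2)$. We have $\int\Phi\,\partial_te(v)=\int v_t(\Phi\mu+[\La^{1/2},\Phi]g)$. Hence, by \eqref{veq} and \eqref{laws},
\begin{equation}\label{Aid}
\begin{split}
\frac d{dt}\int\Phi\,e(v)={}&\int e(v)\,|w_1(\cdot+y)|^2+\int\Big(\frac12\Phi_x\mu^2+\mu\,\Gamma\Big)\\
&+\int\big(\Psi S^\flat-\Phi\mu G_x+G\,\Gamma\big),
\end{split}
\end{equation}
where $\Gamma=\px[\La^{1/2},\Phi]g$.

Both $g$ and $\Phi g$ have spectrum in $[-2,2]$. Thus in $\Gamma$ we may replace $\La^{1/2}$ by $\La^{1/2}P_{\le2}$. The kernel $k$ of this operator satisfies $|k(x)|+|xk'(x)|\lesssim\langle x\rangle^{-3/2}$, and
\[
\Gamma(x)=\int k'(x')\big(\Phi(x-x')-\Phi(x)\big)g(x-x')\,dx'-\Phi_x(x)\,(k*g)(x).
\]
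So $\Gamma$ is an average of products of a translate of $\Phi_x$ and a translate of $g$.

Let $\|f\|_*=\sup_{y'}\|f\,w_1(\cdot+y')\|_{L^2(J\times\R)}$. This seminorm is translation invariant, and the structure of $\rho^\flat$ gives $\iint|\Phi_xf_1f_2|\lesssim\|f_1\|_*\|f_2\|_*$ for any functions $f_1,f_2$. Since $\La v=\La^{1/2}P_{\le2\kappa}g$ and $\|v\|_{L^\infty}^{(p-1)/2}\lesssim\ep^{2/3}$, we have
\[
\|g\|_*\lesssim A_1^{1/2},\qquad\|\La v\|_*\lesssim\kappa^{1/2}A_1^{1/2},\qquad\|v^p\|_*\lesssim\ep^{2/3}A_1^{1/2}.
\]
Therefore
\begin{equation}\label{absorb}
\iint\big(|\Phi_x|\mu^2+|\mu\Gamma|\big)\le C(\kappa^{1/2}+\ep^{2/3})A_1,
\end{equation}
with $C$ independent of $\kappa$. Fix $\kappa$ and $\ep_*$ so that the right side is at most $A_1/2$. Integrating \eqref{Aid} and taking the supremum over $y$, we obtain
\begin{equation}\label{Afinal}
A_1\lesssim\ep^4+\sup_y\Big(\Big|\iint\Psi S^\flat\Big|+\Big|\iint\Phi\mu G_x\Big|+\iint|G\,\Gamma|\Big).
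\end{equation}
The first two integrals are $O(Z\ep^{14/3})$ by Lemma \ref{sources}(ii). The third is
\[
\lesssim\|G\|_*\|g\|_*\lesssim\ep\|G\|_{L^2}A_1^{1/2}\lesssim Z\ep^5.
\]
This proves \eqref{rec}.

\smallskip
\noindent\textbf{The crude bound.} Bernstein's inequality and \eqref{hyp} give $A_1+B_1\lesssim|J|$. To obtain $A_1+B_1\lesssim1+\cS(J)$, we estimate the source terms above by H\"older's inequality in place of Lemma \ref{sources}. The functions $\mu$ and $\Gamma$ are $O(\|u\|_{L^{p+1}})$ in $L^{p+1}$. The functions $u^p$, $G$ and $G_x$ are $O(\|u\|_{L^{p+1}}^p)$ in $L^{(p+1)/p}$. Hence $S$, $\mu G_x$ and $G\Gamma$ are $O(\cS(J))$ in $L^1$, and \eqref{crude} follows.\qed

\section{Almost conservation and the Morawetz estimate}

From now on $c_L$ is given by \eqref{env}. We write
\[
v=u_{\le1},\qquad h=u-v,\qquad G=P_{\le1}(u^p)-v^p.
\]

\begin{prop}\label{acl}
There are $\delta_0,c_0>0$, depending only on $p$ and $\gamma$, with the following property. Let $\delta\le\delta_0$ and $J=[0,T]$, and assume
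\begin{equation}\label{boot}
\sup_{t\in J}\cE(u(t))\le2\delta^2,\qquad\min\{|J|,\cS(J)\}\le\Theta:=\exp\big(c_0\log^2(1/\delta)\big).
\end{equation}
Then $Z^*_{1/C_*}\lesssim1$. Moreover, for $t\in J$, $L>1$ and $8\le q\le3(p-1)$,
\begin{gather}
|\cE(u(t))-\cE(u(0))|\lesssim\delta^3,\label{acl1}\\
L^{2s_c}\omega(L)^2\,\big|\|u_L(t)\|_{L^2}^2-\|u_L(0)\|_{L^2}^2\big|\lesssim\delta^4\omega(L)^{-2},\label{acl2}\\
\|h\|_{L^q(J\times\R)}\lesssim1.\label{acl3}
\end{gather}
\end{prop}

\begin{proof}
Lemma \ref{envlem} gives \eqref{hyp}. Choose $L_1\sim\delta^{(p-1)/2}$, so that $\ep_{L_1}\sim\delta^{1/2}$. For small $\delta$, \eqref{rec} implies
\begin{equation}\label{rec2}
Z_L^*\le C+\delta^{1/4}Z^*_{L/C_*},\qquad L\ge L_1.
\end{equation}
By \eqref{crude}, $Z_L\lesssim\delta^{-4}\Theta$ for $L_1\le L\le1$. Together with \eqref{rec2} at $L=1$, this gives $Z^*_{L_1}\le C\delta^{-4}\Theta+\delta^{1/4}Z^*_{L_1}$. Since $Z^*_{L_1}$ is finite, $Z^*_{L_1}\lesssim\delta^{-4}\Theta$.

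Starting from $L=1/C_*$, we can iterate \eqref{rec2} a number $n\sim\log(1/\delta)$ of times while staying above $L_1$. Hence
\[
Z^*_{1/C_*}\lesssim1+\delta^{n/4-4}\Theta\lesssim1,
\]
provided $c_0$ and $\delta_0$ are small.

Now \eqref{incr} gives \eqref{acl2}, and it shows that $E(v)$ varies by $O(\delta^4)$. Summing with the help of \eqref{weight}, we get \eqref{acl1}. Finally, \eqref{b1} and Bernstein's inequality, applied to $u^{[L]}$, give
\[
\|u_L\|_{L^q(J\times\R)}\lesssim L^{\frac1{p-1}-\frac3q}\ep_L\le\delta\,\omega(L)^{-1}.
\]
Summing over $L>1$ yields \eqref{acl3}.
\end{proof}

\begin{prop}\label{mor}
In the setting of Proposition \ref{acl}, let $p\ge7$ and $\|u(0)\|_{L^2}^2\le\cM$ with $\cM\ge1$. Then for every interval $I\subset J$ with $|I|\ge1$,
\[
\int_I\|v(t)\|_{L^\infty}^{2p+4}\,dt\lesssim\cM^2|I|^{1/3}.
\]
\end{prop}

\begin{proof}
Take $R=|I|^{1/3}/r_0$, with $r_0\le1$ as in Lemma \ref{sources}(iii). Add a subscript $z$ to the quantities of Section \ref{secmono}. Define $\alpha$ by $\alpha(-\infty)=0$ and $\alpha'(x-x')=\int\chi_z(x)\chi_z(x')\,dz$. Then $\|\alpha'\|_{L^1}\sim R^2$, and so
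\[
\mathcal I(t)=\int_{\R^2}\alpha(x-x')\,\tilde e(t,x)\,v(t,x')^2\,dx\,dx'=O(R^2\cM^2).
\]
We have $\mathcal I'=\int\Psi_1\tilde e_t+\int\Psi_2(v^2)_t$, where
\[
\|\Psi_1\|_{L^\infty}+\|\Psi_2\|_{L^\infty}\lesssim R^2\cM,\qquad\px\Psi_1=\int m_z\chi_z\,dz,\qquad\px\Psi_2=-\int\mathfrak e_z\chi_z\,dz.
\]
The fluxes $\mathfrak j$ and $\mathfrak k$ depend linearly on the derivative of the weight. Thus \eqref{massflux} and \eqref{enflux} give
\begin{align*}
\mathcal I'={}&\int(m_z\mathfrak k_z-\mathfrak e_z\mathfrak j_z)\,dz+\frac12\int m_z\Big(\int G\,\cK_zv\,dx\Big)dz\\
&-\int\Psi_1\Big(\mu G_x+\frac12(G\La v)_x\Big)dx-2\int\Psi_2\,vG_x\,dx.
\end{align*}
We integrate this over $I$. Since $\px\Psi_1=\alpha'*v^2$ and $\px\Psi_2=-\alpha'*\tilde e$, Lemma \ref{sources}(iii) applies to $R^{-2}\Psi_1$ and $R^{-2}\Psi_2$. So the second line contributes $O(R^2\cM)$.

We have $\int m_z\,dz\lesssim R\cM$, and $\|G\|_{L^2(J\times\R)}\lesssim1$ by Lemma \ref{sources}(i). By \eqref{K1}, the term with $\cK_z$ contributes $O(\cM^{3/2}|I|^{1/2})$. Lemma \ref{mono} now yields
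\[
\int_I\int b_z^2\,dz\,dt\lesssim\cM^2\big(R^2+|I|^{1/2}+R^{-1}|I|\big)\lesssim\cM^2R^2.
\]
Both $v$ and $v_x$ are $O(1)$. Hence $b_z\gtrsim\|v(t)\|_{L^\infty}^{p+2}$ whenever $z$ is within distance $R$ of a maximum point of $|v(t)|$. Dividing by $R$ finishes the proof.
\end{proof}

\section{Global well-posedness and scattering}

We first turn Proposition \ref{mor} into a bound that does not depend on $|J|$. As in the scattering argument of \cite{ADM}, we split the Duhamel integral into the recent and the distant past.

\begin{prop}\label{spacetime}
Under the assumptions of Proposition \ref{mor}, $\cS(J)\lesssim\cM^{C_0}$ for some $C_0=C_0(p)$.
\end{prop}

\begin{proof}
Call a quantity \emph{polynomial} if it is $O(\cM^{C(p)})$. Since $|v|\lesssim1$ and \eqref{acl3} holds, it suffices to show that $\int_J\int v^6$ is polynomial. This is clear if $|J|<1$. Otherwise divide $J$ into intervals of length between $1$ and $2$, which we call tiles. Let $\nu=\nu_0\cM^{-5/2}$, with $\nu_0$ a small constant. A tile is \emph{bad} if $\|v(t)\|_{L^\infty}>\nu$ for some $t$ in it.

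\smallskip
\noindent\textbf{Step 1: bad tiles are sparse.} By \eqref{veq}, Bernstein's inequality and $\|G\|_{L^2(J\times\R)}\lesssim1$,
\[
\|v(t)-v(t')\|_{L^\infty}\lesssim|t-t'|^{1/2}\qquad\text{for }|t-t'|\le1.
\]
So each bad tile contributes $\gtrsim\nu^{2p+6}$ to the integral in Proposition \ref{mor}. It follows that an interval $I\subset J$ with $|I|\ge1$ meets at most $n_0|I|^{1/3}$ bad tiles, where $n_0\geq1$ is polynomial.

\smallskip
\noindent\textbf{Step 2: quiet intervals.} Suppose $|v|\le\nu$ on $I\times\R$. With norms over $I\times\R$, and because $p\ge7$,
\begin{equation}\label{quiet}
\|u^p\|_{L^{6/5}}\lesssim\nu^2\|v\|_{L^6}^5+\|h\|_{L^{6p/5}}^p.
\end{equation}
We apply \eqref{str} to $v_t+\px\La v=-\px P_{\le1}(u^p)$. By \eqref{acl3} and a continuity argument, $\|v\|_{L^6}\lesssim\cM^{1/2}$.

On a single tile $\iint v^6\lesssim\cM$. So for every interval $I\subset J$,
\begin{equation}\label{count}
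\int_I\int v^6\lesssim\cM^3\big(1+\#\{\text{bad tiles meeting }I\}\big).
\end{equation}
Interpolation between $L^2$ and $L^{p+1}$ gives $\int_I\int|h|^p\lesssim(\cM|I|)^{1/(p-1)}$. Together with Step 1 this shows that
\[
\int_I\int|u|^p\le n_1|I|^{1/3}\qquad\text{for }|I|\ge1,
\]
with $n_1$ polynomial. By \eqref{disp} and a dyadic decomposition in $t-t'$, we obtain for $t\in J$ and $1\le\ell\le t$
\begin{equation}\label{far}
\Big\|\int_0^{t-\ell}W(t-t')\,\px P_{\le1}(u^p)(t')\,dt'\Big\|_{L^\infty}\le Cn_1\ell^{-1/6}.
\end{equation}
Fix a polynomial $\ell$ for which the right side is at most $\nu/4$.

\smallskip
\noindent\textbf{Step 3: smallness persists.} Call a tile \emph{exceptional} if it contains a time $t$ with
\[
\|W(t)v(0)\|_{L^\infty}>\nu/4\qquad\text{or}\qquad\|h\|^p_{L^{6p/5}(([t-\ell,t]\cap J)\times\R)}>\nu_0\nu.
\]
The free wave $W(t)v(0)$ has first derivatives $O(1)$ and $L^6_{t,x}$ norm $O(\cM^{1/2})$. Thus the first condition holds in $O(\cM^3\nu^{-8})$ tiles. By \eqref{acl3}, the second holds in $O(\ell(\nu_0\nu)^{-6/5})$ tiles. Both numbers are polynomial.

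Let $J'$ be a maximal run of tiles that are not exceptional. Suppose that $|v|\le\nu$ on $[t-\ell,t]\times\R$, with $[t-\ell,t]\subset J'$. By Bernstein's inequality, \eqref{str} and \eqref{quiet}, the Duhamel integral over $[t-\ell,t]$ is bounded in $L^\infty$ by
\[
C(\nu^2\cM^{5/2}+\nu_0\nu)\le\nu/4.
\]
Adding the free wave and \eqref{far}, we get $\|v(t)\|_{L^\infty}\le3\nu/4$. By continuity, the bound $|v|\le\nu$ then persists until the end of $J'$.

By Step 1, such an interval $[t-\ell,t]$ occurs in any initial part of $J'$ of length $C(n_0\ell)^{3/2}$. So each run contains polynomially many bad tiles, and hence so does $J$. We conclude by \eqref{count}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
For Theorem \ref{main} let $\Omega(L)=L^{s-s_c}$ and $\gamma=s-s_c$. For Theorem \ref{main2} let $\Omega(L)=e^{\beta\sqrt{\log L}}$, $\gamma=\frac1{2(p-1)}$ and $s=s_c$. In either case the norm in the hypothesis is equivalent to the one defined by
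\[
\|f\|_\Omega^2=\|f\|_{L^2}^2+\sum_{L>1}L^{2s_c}\Omega(L)^2\|f_L\|_{L^2}^2.
\]
Because of the symmetry $u(t,x)\mapsto u(-t,-x)$, we only consider $t\ge0$. When $p=5$ we set $C_0=0$.

\smallskip
\noindent\textbf{Rescaling.} Let $u_0\in H^\infty$ and $\cN\ge2+\|u_0\|_\Omega$. For a large dyadic $\lambda$ put $\omega(L)=\Omega(\lambda L)/\Omega(\lambda)$ and $f=u^{[\lambda]}(0)$. The sum over $L>1$ in $\cE(f)$ is at most $\cN^2\Omega(\lambda)^{-2}$. For large $\lambda$,
\[
\|\La^{1/2}f_{\le1}\|_{L^2}\lesssim\cN\max_{1\le L\le\lambda}(L/\lambda)^{\frac1{p-1}}\,\Omega(L)^{-1}=\cN\,\Omega(\lambda)^{-1}.
\]
Sobolev embedding and interpolation give $\|f_{\le1}\|_{L^{p+1}}^{p+1}\lesssim\|\La^{1/2}f_{\le1}\|_{L^2}^2\|f\|_{\dot H^{s_c}}^{p-1}$. Hence, for a suitable constant $C_1$,
\[
\cE(f)\le\delta^2,\qquad\text{where }\delta:=C_1\cN^{(p+1)/2}\,\Omega(\lambda)^{-1}.
\]
We require that
\begin{equation}\label{lambda}
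\lambda\ge\lambda_0(p,\Omega),\qquad\lambda\ge\cN^2,\qquad\Omega(\lambda)\ge C_1^2\cN^{p+1}.
\end{equation}
Then $\delta\le\Omega(\lambda)^{-1/2}\le\delta_0$ and $\|f\|_{L^2}^2\le\lambda^2=:\cM$. The sum $\sum\omega(L)^{-1}$ is $O(1)$ for the first choice of $\Omega$ and $O(\sqrt{\log\lambda})$ for the second. So \eqref{weight} holds if $\lambda_0$ is large. Moreover
\begin{equation}\label{Theta}
\Theta\ge\exp\big(\tfrac{c_0}4\log^2\Omega(\lambda)\big)\ge\lambda^{2C_0+3}.
\end{equation}
For the first choice of $\Omega$ this holds when $\lambda_0$ is large. For the second it holds when $c_0\beta^2\ge4(2C_0+3)$, and this fixes $\beta$.

\smallskip
\noindent\textbf{A priori bounds.} By \eqref{acl1} and continuity, $\cE(u^{[\lambda]}(t))\le2\delta^2$ on $[0,\Theta]$. Given $T$, choose $\lambda$ satisfying \eqref{lambda} and $\lambda^2T\le\Theta$, which is possible by \eqref{Theta}. We undo the scaling, using conservation of mass for the frequencies below $\lambda$, and find
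\begin{equation}\label{apriori}
\sup_{0\le t\le T}\|u(t)\|_\Omega\lesssim\lambda^{s_c}\Omega(\lambda)\cN\lesssim\lambda^2.
\end{equation}
By \eqref{acl3}, $u$ is also bounded in $L^{2p}([0,T]\times\R)$ in terms of $\cN$ and $T$. In Theorem \ref{main} we can take $\log\lambda\sim\log\cN+\sqrt{\log(2+T)}$, which gives \eqref{growth}.

Now let $p\ge7$, and take the least $\lambda$ satisfying \eqref{lambda}. Suppose that $u^{[\lambda]}$ satisfies $\cE\le2\delta^2$ on an interval $J=[0,T']$, and that $\cS(J)\le\Theta$. Propositions \ref{acl} and \ref{spacetime} improve these bounds to
\[
\cE\le\tfrac32\delta^2,\qquad\cS(J)\le C\lambda^{2C_0}\le\Theta/2.
\]
By continuity they hold for every $T'$. Thus \eqref{apriori} holds for all $T$ with the same $\lambda$. By \eqref{acl3} and the boundedness of $v$, we also get bounds for $u$ in $L^q([0,\infty)\times\R)$, $p+1\le q\le3(p-1)$, that are polynomial in $\lambda$. In Theorem \ref{main} we have $\lambda\lesssim\cN^C$, which gives \eqref{uniform}.

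\smallskip
\noindent\textbf{Rough data.} Let $\|u_0\|_\Omega<\infty$, and let $u$ be the $H^s$ solution on its maximal interval $[0,T^*)$. By Proposition \ref{lwp}, the smooth solutions with data $P_{\le2^n}u_0$ converge to $u$ in $C([0,T];H^s)$ for every $T<T^*$. So $u$ inherits the bounds above, and $u^{[\lambda]}$ inherits \eqref{acl2}. Therefore, if $T^*<\infty$ or $p\ge7$,
\begin{equation}\label{tails}
\lim_{L\to\infty}\ \sup_{0\le t<T^*}\|u(t)-u_{\le L}(t)\|_{H^s}=0.
\end{equation}

Suppose that $T^*<\infty$. Then $u^p\in L^2([0,T^*)\times\R)$, so by the equation each $u_{\le L}(t)$ converges in $L^2$ as $t\uparrow T^*$. By \eqref{tails}, $u(t)$ converges in $H^s$. Proposition \ref{lwp}(i), applied in a neighborhood of the limit, extends $u$ beyond $T^*$, which is a contradiction. Hence $u$ is global. Uniqueness and continuous dependence on compact time intervals follow by iterating the local theory.

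Finally, for $p\ge7$ we have $u^p\in L^{6/5}([0,\infty)\times\R)$. By \eqref{str}, $W(-t)u_{\le L}(t)$ converges in $L^2$ as $t\to\infty$, for each $L$. In view of \eqref{tails}, $W(-t)u(t)$ converges in $H^s$.
\end{proof}

\end{document}
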